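\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\E{\mathbf E}\def\I{\mathrm I}\def\d{\mathrm d}\def\e{\mathrm e}
\def\eps{\varepsilon}\def\cA{\mathcal A}\def\cQ{\mathcal Q}\def\cK{\mathcal K}
\def\cF{\mathcal F}\def\bx{\mathbf x}\def\by{\mathbf y}\def\bz{\mathbf z}
\def\bh{\mathbf h}\def\bX{\mathbf X}\def\bY{\mathbf Y}\def\bZ{\mathbf Z}
\def\bW{\mathbf W}\def\bm{\mathbf m}\def\osc{\operatorname{osc}}
\allowdisplaybreaks

\begin{document}
\title[McKean--Vlasov limits with microscopic interactions]{Hydrodynamic limit and propagation of chaos for McKean--Vlasov systems with microscopic interactions}
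\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ diffusing particles in $\R^d$ whose diffusion and drift coefficients depend on their neighbours at distance of order $N^{-1/d}$. Such a system is in general not reversible, and its invariant measures are unknown. Assuming that the diffusion coefficient lies in a fixed neighbourhood of the identity, we prove the hydrodynamic limit and propagation of chaos, in every dimension, for all times and for every initial law. The limit is the unique weak solution of
$$
\d X_t=\sqrt{2\bar a(\rho_t(X_t))}\,\d W_t+\bar b(\rho_t(X_t))\,\d t,
$$
where $\rho_t$ is the density of $X_t$, and $\bar a,\bar b$ are long-time averages of the microscopic dynamics. The proof rests on a bound for the total influence of one particle on all the others, uniform in time and in the number of particles.

\medskip\noindent
{\bf AMS 2020 Mathematics Subject Classification: 60K35, 60H10, 82C22, 35Q84}
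\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivations and main results}
Let $W^1,W^2,\dots$ be independent Brownian motions in $\R^d$, $d\ge1$. We study the system $\bX=(X^1,\dots,X^N)$ given by
\begin{equation}\label{PS}
\d X^i_t=\sigma_i(\eps^{-1}\bX_t)\,\d W^i_t+b_i(\eps^{-1}\bX_t)\,\d t,\qquad i=1,\dots,N. \tag{\bf PS}
\end{equation}
Here $\sigma_i(\bx)$ and $b_i(\bx)$ are functions of the configuration seen from $x_i$, and $\eps$ is the range of the interaction. A model case is that of local averages:
\begin{equation}\label{model}
\sigma_i(\bx)=\I+\frac{\sum_{j\ne i}\Sigma(x_i-x_j)}{\sum_{j}\chi(x_i-x_j)},\qquad
b_i(\bx)=\frac{\sum_{j\ne i}B(x_i-x_j)}{\sum_{j}\chi(x_i-x_j)}.
\end{equation}
For $\chi\equiv1$ and $\eps=1$ this is the usual mean-field system. Zhao \cite{Zha20} proved that its McKean--Vlasov equation is well posed for elliptic H\"older diffusion kernels and singular drift kernels. The main difficulty there is that the law enters the diffusion coefficient. This dependence becomes still more singular as the range shrinks to zero, when one expects an equation of the form
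\begin{equation}\label{MV}
\d X_t=\sqrt{2\bar a(\rho_t(X_t))}\,\d W_t+\bar b(\rho_t(X_t))\,\d t,\qquad {\rm law}(X_0)=\pi. \tag{\bf MV}
\end{equation}

\begin{definition}[weak solutions]
A weak solution of \eqref{MV} consists of a Brownian motion $W$ and a continuous adapted process $X$ on some filtered probability space, and a Borel function $\rho\ge0$, such that ${\rm law}(X_t)=\rho_t(x)\d x$ for a.e.\ $t>0$ and \eqref{MV} holds in integral form.
\end{definition}

If $N\eps^d\to\infty$, each particle averages over many neighbours, and the law of large numbers suggests explicit formulas for $\bar a$ and $\bar b$. Throughout this paper we take instead
$$
\eps=N^{-1/d}.
$$
A typical particle then has $O(1)$ neighbours, and its diffusion coefficient has fluctuations of order one however large $N$ is. This is the scaling of hydrodynamic limits. The usual theory of such limits computes the effective coefficients from a known family of invariant measures. No such family is known for \eqref{PS}, which in general has neither detailed balance nor a comparison principle. This leads to two questions.
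\begin{enumerate}[({\bf Q}$_1$)]
\item Are the long-time averages seen by a particle determined by the density around it?
\item Does chaos propagate in \eqref{PS}, and is the limit equation \eqref{MV} well posed?
\end{enumerate}

We answer both affirmatively for all $\sigma$ in a ball around the identity, in a space $\cA_0$ of translation invariant many-body interactions with exponential decay. The radius of the ball depends only on $d$. The drift is an arbitrary element of $\cA_0$, and there is no restriction on the time or the initial law. The answer to ({\bf Q}$_1$) is Theorem \ref{Thm:Eff}, together with Lemma \ref{Le:LE}. The answer to ({\bf Q}$_2$) is Theorem \ref{Thm:PoC}, our main result. For the model \eqref{model} it gives the following.

\begin{theorem}\label{Thm:model}
Let $\chi(x)=\exp(-2\sqrt{1+|x|^2})$. There is $\delta_1=\delta_1(d)>0$ with the following property. Let $\sigma,b$ be given by \eqref{model}, where $\Sigma,B\in C^1$ satisfy
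$$
|\Sigma|+|\nabla\Sigma|\le\delta_1\chi,\qquad \sup\,(|B|+|\nabla B|)/\chi<\infty .
$$
Then there are bounded functions $\bar a,\bar b$, locally Lipschitz on $(0,\infty)$ and depending only on $\Sigma,B$, such that for every probability measure $\pi$ on $\R^d$:
\begin{enumerate}
\item equation \eqref{MV} has a weak solution $X$, unique in law;
\item if $X_0^1,\dots,X_0^N$ are independent with law $\pi$ and $\eps=N^{-1/d}$, then for each $k$ the processes $X^1,\dots,X^k$ converge jointly in law, as $N\to\infty$, to $k$ independent copies of $X$.
\end{enumerate}
\end{theorem}

Some restriction on $\sigma$ is to be expected, since a diffusivity that decreases strongly with the density is predicted to cause phase separation \cite{TC08}. We do not identify the threshold, and we give no rate of convergence in $N$.

\subsection{Related literature}
For a fixed range, propagation of chaos with Lipschitz coefficients is classical \cite{Szn91}. H\"older diffusion coefficients depending on the law are treated by Zhao \cite{Zha20} for the limit equation, and by Chaudru de Raynal and Frikha \cite{CF21} for the particle approximation. Grass, Guillin and Poquet \cite{GGP24} obtained the sharp rate in relative entropy when the interaction in the diffusion is small.

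Density dependent equations such as \eqref{MV} were studied through nonlinear Fokker--Planck equations by Barbu and R\"ockner \cite{BR20}. Their derivation from moderately interacting particles goes back to Oelschl\"ager \cite{Oel85}; see \cite{BM26} for recent rates when the interaction is in the drift. Interactions in the diffusion were treated by Jourdain and M\'el\'eard \cite{JM98} and in \cite{CDHJ21}, with a range that shrinks logarithmically. In all of these derivations the number of neighbours tends to infinity.

When that number stays bounded, the main tools are the entropy methods of Guo, Papanicolaou and Varadhan \cite{GPV88} and Yau \cite{Yau91}; see \cite{Spo91,KL99}. Varadhan \cite{Var91} treated Brownian particles with a repulsive pair potential in dimension one, which are reversible for Gibbs measures. Giunti, Gu and Mourrat \cite{GGM22} developed quantitative homogenization for particles whose diffusion matrix depends on their neighbours. Their generator is in divergence form, so that Poisson measures are reversible. Tagged particles out of equilibrium were studied for symmetric exclusion \cite{Rez94} and one-dimensional zero-range processes \cite{JLS09}, both of which have product invariant measures.

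Much less is known without explicit invariant measures. Monotonicity can replace them in one-dimensional attractive systems \cite{BGRS06}, and Bricmont and Kupiainen \cite{BK13} obtained linear diffusion for weakly coupled maps by renormalization. The steady states of generic anisotropic conservative dynamics without detailed balance are predicted to have correlations decaying only like $|x|^{-d}$, even at weak coupling \cite{GLMS90}. So a small interaction should not be expected to produce a rapidly mixing Gibbs state. To our knowledge, Theorem \ref{Thm:PoC} is the first hydrodynamic limit for an open set of locally interacting diffusions, with no reversibility, monotonicity or assumption on invariant measures.

\subsection{Main strategy}
Pass to microscopic variables and drop the drift. Let $U_k(t,\bx)$ be the expected integral over $[0,t]$ of a local quantity seen by particle $k$. Theorem \ref{Thm:Sens} says that deleting one particle changes the vector $(U_k/t)_k$ by $O(1)$ in $\ell^1$, and that moving it by a unit distance changes this vector by $O(t^{-1/2})$. A Gronwall argument would give bounds exponential in $t$, which are useless at times of order $N^{2/d}$.

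To prove this, we consider the difference $w$ between the values of $U$ with and without an extra particle. It is the particle analogue of the linear functional derivative used in \cite{Zha20,CF21}. By exchangeability, $w$ solves a \emph{closed} linear equation. Its principal part is the Laplacian in the extra particle plus the full interacting generator of the others. These two operators commute, so the Calder\'on--Zygmund inequality applies along each path of the other particles. This step is in the spirit of Krylov and Priola \cite{KP17} and of the perturbation argument of Stroock and Varadhan \cite{SV79}.

The remaining terms are small multiples of $\nabla^2w$, but they are evaluated after the extra particle has exchanged places with a neighbour. We have no bound on the effect of this exchange on the law of the configuration. We therefore build the exchanges into the norm, by a sup-convolution with a quadratic-linear cost as in \cite{Mau91}. The resulting norm is compared with the original one by a coupling with change of measure, adapted from \cite{ATW06,Wan11}.

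The sensitivity estimate allows us to replace any locally homogeneous configuration by a lattice of the same density. This takes the place of the one-block and two-blocks estimates.

\subsection{Organization of the article}
Section \ref{Sec:Pre} contains the assumptions and some tools. The sensitivity estimate is proved in Section \ref{Sec:Sens}, the effective coefficients are constructed in Section \ref{Sec:Eff}, and the limit $N\to\infty$ is taken in Section \ref{Sec:PoC}. Lemmas \ref{Le:A} and \ref{Le:Coup} are proved in the appendix. We use the following notation.
\begin{itemize}
\item $C$ denotes a constant depending only on $d$. Further dependence is shown by subscripts.
\item $|\cdot|$ is the Euclidean norm of a vector or tensor, and $\langle x\rangle=\sqrt{1+|x|^2}$.
\item $\nabla_i$ is the gradient in $x_i$. The configuration $\bx^{\hat\imath}$ is $\bx$ with particle $i$ deleted, the other labels being kept.
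\item $p_s$ is the kernel of $\e^{s\Delta/2}$ on $\R^d$, and $B_n$ is the ball of radius $n$ centred at $0$.
\item $\omega_{z,R}(x)=\exp(-\langle (x-z)/R\rangle)$, so that $|\nabla\log\omega_{z,R}|\le1/R$.
\end{itemize}

\section{Some preparations}\label{Sec:Pre}

Let $g(x,\eta)$ be a function of a point $x\in\R^d$ and a finite sum $\eta$ of Dirac masses, with values in a Euclidean space. For a finite configuration $\bx$ put $g_i(\bx)=g(x_i,\sum_{j\ne i}\delta_{x_j})$. We call $g$ an \emph{observable} if the functions $g_i$ are $C^1$ for every number of particles. Set
$$
D_ig_j(\bx)=g_j(\bx)-g_j(\bx^{\hat\imath})\quad(j\ne i),\qquad D_ig_i=g_i,
$$
and
\begin{equation}\label{norm}
\|g\|_{\cA}=\sup_{N,\bx,i}\ \sum_{j=1}^N\Big(|\nabla_jg_i|+\e^{|x_i-x_j|}\big(|D_ig_j|+|\nabla_ig_j|\big)\Big).
\end{equation}
In particular $|g|\le\|g\|_\cA$. Let $\cA$ be the space of observables of finite norm, and let $\cA_0$ consist of those that are invariant under simultaneous translation of all particles. Our standing assumption is
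\begin{equation}\label{A}
\sigma,b\in\cA_0,\qquad \delta:=\|\sigma-\I\|_\cA\le\delta_0. \tag{\bf A}
\end{equation}
The constant $\delta_0\le1/60$ depends only on $d$ and will be decreased finitely many times. For $a=\frac12\sigma\sigma^\top$, the product rule gives $\|a-\frac12\I\|_\cA\le2\delta$. The coefficients of \eqref{PS} are bounded and Lipschitz, so \eqref{PS} has a unique strong solution. Initial data are always independent of the Brownian motions.

\begin{lemma}\label{Le:A}
\begin{enumerate}[(i)]
\item Let $\chi=\e^{-2\langle\cdot\rangle}$ and $n_i=\sum_j\chi(x_i-x_j)$. Let $S,f$ be $C^1$ with $|S|+|\nabla S|\le\chi$ and $|f(s)|+|sf'(s)|\le1$. Then the observables $n_i^{-1}\sum_{j\ne i}S(x_i-x_j)$ and $f(n_i)$ belong to $\cA_0$ and have norm at most $C$.
\item If $g\in\cA$, then $\sum_i|g_i(\bx)-g_i(\by)|^2\le9\|g\|_\cA^2\sum_j(|x_j-y_j|^2\wedge1)$.
\item Let $g\in\cA$, $|\nabla\log\omega|\le1$ and $\phi\in C^1$ with $|\phi|+|\nabla\phi|\le\omega$. Then $F(x,\eta)=\phi(x)g(x,\eta)$ satisfies $\sum_k(|D_iF_k|+|\nabla_iF_k|)\le2\|g\|_\cA\,\omega(x_i)$.
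\end{enumerate}
\end{lemma}

\begin{remark}
Take $\sigma_i=f(n_i)\I$ and $b=0$. Detailed balance for a density $m$ means $\nabla_i(f(n_i)^2m)=0$ for all $i$. This forces $\nabla_1\nabla_2\log(f(n_1)/f(n_2))=0$, which fails for general $f$ once $N\ge3$.
\end{remark}

The microscopic system without drift is
\begin{equation}\label{micro}
\d Y^i_t=\sigma_i(\bY_t)\,\d W^i_t,\qquad i=1,\dots,N.
\end{equation}
Its semigroup is denoted by $P_t$ and its generator by $L^N=\sum_ia_i:\nabla_i^2$. Each $Y^k_t-Y^k_0$ is a martingale with Gaussian tails at scale $\sqrt t$. Hence, if $\bY_0=\bx$, $t\le\ell^2\le R^2$ and $|\nabla\log\omega|\le1/R$,
\begin{equation}\label{weight}
\E|\omega(Y^k_t)-\omega(x_k)|\le\omega(x_k)\,\E\big(\e^{|Y^k_t-x_k|/R}-1\big)\le C\frac\ell R\,\omega(x_k).
\end{equation}

We shall use four classical results.

\begin{lemma}\label{Le:Cl}
\begin{enumerate}[(i)]
\item {\rm(Schauder theory, \cite[Ch.~IV]{LSU68})} Let $\mathsf a$ and $f$ be bounded and Lipschitz on $\R^n$, with $\mathsf a$ uniformly elliptic. Then $\partial_tu=\mathsf a:\nabla^2u+f$, $u(0)=0$, has a solution in $C_b^{1,2}([0,T]\times\R^n)$ for which $\nabla^2u$ is $\frac12$-H\"older in space, uniformly in time.
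\item {\rm(Calder\'on--Zygmund inequality, \cite[Ch.~IV]{LSU68})} For $1<p<\infty$, the operator $\cK f(s)=\int_s^T\nabla^2p_{s'-s}*f(s')\,\d s'$ is bounded on $L^p([0,T]\times\R^d)$, with norm at most $C_p$.
\item {\rm(Krylov's estimate, \cite[Theorem 2.3.4]{Kry80})} If $X$ is an It\^o process in $\R^d$ with bounded drift and bounded, uniformly elliptic diffusion matrix, then $f\mapsto\E\int_0^Tf(t,X_t)\,\d t$ is a bounded functional on $L^{d+1}([0,T]\times\R^d)$.
\item {\rm(\cite[Theorems 7.1.6 and 6.4.3]{SV79})} There is $c(d)>0$ such that the martingale problem for $\mathsf a(t,x):\nabla^2+\mathsf b(t,x)\cdot\nabla$ on $\R^d$ is well posed whenever $\mathsf a,\mathsf b$ are bounded and Borel and $|\mathsf a-\frac12\I|\le c(d)$.
\end{enumerate}
\end{lemma}

Part (i) is used only qualitatively, since its constants depend on the number of particles.

The last tool concerns \eqref{micro} with one free particle added, which carries the label $0$. Write $\bz=(x,\bx)=(z_0,\dots,z_N)$. Let $K_s=\e^{s\Delta_x/4}$, and let $Q_s=K_sP_s$, where $P_s$ acts on $\bx$. Put
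$$
V(\bz)=\sum_{j=0}^N(\langle z_j\rangle-1).
$$
This function is $1$-Lipschitz in each $z_j$ separately. For a bounded continuous function $\Phi$ with values in a finite-dimensional normed space, define
\begin{equation}\label{star}
\Phi^*(\bz)=\sup_{\bz'}\e^{-V(\bz'-\bz)/4}|\Phi(\bz')|,\qquad \widehat Q_s\Phi=(Q_s|\Phi|^2)^{1/2}.
\end{equation}

\begin{lemma}\label{Le:Coup}
For all such $\Phi$ and all $N$,
\begin{align}
(\widehat Q_s\Phi)^*&\le2(Q_s|\Phi|^4)^{1/4}+2\e^{-s/240}\big(Q_s(\Phi^*)^4\big)^{1/4}, &&s\ge0,\label{coup}\\
|Q_s\Phi(\bz+\bh)-Q_s\Phi(\bz)|&\le3s^{-1/2}|\bh|\int_0^1\widehat Q_s\Phi(\bz+r\bh)\,\d r,&&0<s\le1.\label{grad}
\end{align}
\end{lemma}

\section{Sensitivity estimate}\label{Sec:Sens}

For an observable $F$ put $U^F_k(t,\bx)=\int_0^tP_sF_k(\bx)\,\d s$. By exchangeability, $U^F_k$ is a function of $x_k$ and of the unlabelled configuration of the other particles, so $D_iU^F_k$ is defined.

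\begin{theorem}[Sensitivity]\label{Thm:Sens}
Assume \eqref{A}. Let $\ell\ge4$, and let $\omega$ be a bounded positive $C^1$ function with $|\nabla\log\omega|\le1/\ell$. Let $F$ be a real observable such that, for all $N,\bx,i$,
\begin{equation}\label{F}
\sum_k\big(|D_iF_k|+|\nabla_iF_k|\big)(\bx)\le\omega(x_i).
\end{equation}
Then for all $N,\bx,i$ and $T\le\ell^2$,
\begin{equation}\label{sens}
\sum_k\big(|D_iU^F_k|+\ell\,|\nabla_iU^F_k|\big)(T,\bx)\le C\ell^2\omega(x_i).
\end{equation}
\end{theorem}

We first derive the equation for $D_iU^F$ and introduce the norms in which it will be solved. Write $U=U^F$. Take $N+1$ particles $\bz=(x,\bx)$, with $N\ge0$, and let $i=0$. Define the families, indexed by $k=0,\dots,N$,
$$
w_k=D_0U_k,\qquad H_k=\nabla_0^2w_k=\nabla^2_0U_k,\qquad f_k=D_0F_k.
$$
By Lemma \ref{Le:Cl}(i), $w\in C_b^{1,2}$ and $H$ is uniformly $\frac12$-H\"older in $\bz$ on $[0,T]$. Put $c_j=D_0(a-\frac12\I)_j$. Then
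\begin{equation}\label{cj}
L^{N+1}=\tfrac12\Delta_0+L^N+\sum_{j=0}^Nc_j:\nabla_j^2,\qquad
\sum_{j=0}^N\e^{|z_0-z_j|}\big(|c_j|+|\nabla_0c_j|\big)\le2\delta .
\end{equation}
Let $\iota_j$ be the transposition of $0$ and $j$, acting on labels and on the coordinates of $\bz$. Since $U_k(\bz)=U_{\iota_jk}(\iota_j\bz)$, we have $\nabla_j^2U_k(\bz)=H_{\iota_jk}(\iota_j\bz)$. Subtracting the backward equations for $N+1$ and $N$ particles, we obtain the closed equation
\begin{equation}\label{closed}
\partial_tw=(\tfrac12\Delta_0+L^N)w+G,\qquad
G_k(t,\bz)=f_k(\bz)+\sum_{j=0}^Nc_j(\bz):H_{\iota_jk}(t,\iota_j\bz),
\end{equation}
with $w(0)=0$. The semigroup of $\frac12\Delta_0+L^N$ is $Q_sK_s$, so
\begin{equation}\label{Duh}
w(t)=\int_0^tQ_sK_sG(t-s)\,\d s .
\end{equation}

Fix $p=d+3$ and $\alpha\in[-1,1]^{N+1}$. For a family $v=(v_k)$ of numbers or tensors let
$$
|v|_\alpha^p=\Big|\sum_k\alpha_kv_k\Big|^p+\sum_k|v_k|^p .
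$$
This substitute for the $\ell^1$ norm is compatible with singular integrals. A transposition changes $\sum_k\alpha_kv_k$ by at most $4\max_k|v_k|$, so
\begin{equation}\label{alpha}
|(v_{\iota_jk})_k|_\alpha\le6|v|_\alpha,\qquad |v|_\alpha\le2\sum_k|v_k| .
\end{equation}
For functions with values in such families, $|\cdot|$ means $|\cdot|_\alpha$ in the rest of this section, including in \eqref{star}.

Fix the point $(y,\by)$ at which \eqref{sens} is to be proved. Let $\bY$ solve \eqref{micro} with $N$ particles and $\bY_0=\by$, and put $\varpi(x)=\e^{-2|x-y|/\ell}$. Let $\tau_h\Phi(t,x,\bx)=\Phi(t,x+h,\bx)$. Let $\osc_r\Phi(t,\bz)$ be the supremum of $|\Phi(t,\bz')-\Phi(t,\bz)|$ over all $\bz'$ obtained from $\bz$ by moving \emph{one} particle by at most $r$. For functions on $[0,T]\times(\R^d)^{N+1}$ define
\begin{align*}
\|\Phi\|_{(0)}&=\Big(\E\int_0^T\!\!\int_{\R^d}|\Phi(T-s,x,\bY_s)|^p\varpi(x)^p\,\d x\,\d s\Big)^{1/p},\qquad
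\|\Phi\|_{(1)}=\|\Phi^*\|_{(0)},\\
\|\Phi\|_{(2)}&=\|\Phi\|_{(1)}+\sup_{0<|h|\le1}|h|^{-1/2}\|\tau_h\Phi-\Phi\|_{(1)},\\
\|\Phi\|_{(3)}&=\|\Phi\|_{(1)}+\sup_{0<r\le1}r^{-1/2}\|\osc_r\Phi\|_{(1)} .
\end{align*}
These norms increase with their index. They are finite for $H$ and $G$, which are bounded and $\frac12$-H\"older in $\bz$. The main technical result is the following lemma, whose constants do not depend on $N,\ell,T,\alpha,y,\by$.

\begin{lemma}\label{Le:Key}
We have
\begin{align}
\|H\|_{(0)}&\le C\|G\|_{(0)},\label{k1}\\
\|H\|_{(3)}&\le C\|H\|_{(0)}+C\|G\|_{(2)},\label{k2}\\
\|G\|_{(2)}&\le C\delta\|H\|_{(3)}+C\ell^{(d+2)/p}\omega(y).\label{k3}
\end{align}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{Thm:Sens}]
By \eqref{k1} and \eqref{k2}, $\|H\|_{(3)}\le C\|G\|_{(2)}$. If $\delta_0$ is small, \eqref{k3} then gives $\|G\|_{(0)}\le\|G\|_{(2)}\le C\ell^{(d+2)/p}\omega(y)$. Since $p>d+2$, for $j=0,1$ the function $\nabla^jp_s(y-x)/\varpi(x)$ has norm $C\ell^{2-j-(d+2)/p}$ in $L^{p/(p-1)}((0,\ell^2)\times\R^d)$. By \eqref{Duh} and H\"older's inequality,
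$$
|\nabla_0^jw(T,y,\by)|_\alpha\le\E\int_0^T\!\!\int|\nabla^jp_s(y-x)|\,|G(T-s,x,\bY_s)|_\alpha\,\d x\,\d s\le C\ell^{2-j}\omega(y).
$$
This holds for every $\alpha$. Take $\alpha_k$ to be the sign of $w_k(T,y,\by)$, and then in turn the sign of each component of $\nabla_0w_k=\nabla_0U_k$ at that point. This proves \eqref{sens}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Le:Key}]
(1) Put $\widetilde G(s,x)=G(T-s,x,\bY_s)$, a random function which is bounded and H\"older in $x$. By \eqref{Duh} and the Markov property of $\bY$,
$$
H(T-s,x,\bY_s)=\E\big[\cK\widetilde G(s,x)\,\big|\,\cF_s\big].
$$
The difference $\varpi\cK\widetilde G-\cK(\varpi\widetilde G)$ is bounded by the space-time convolution of $\varpi|\widetilde G|$ with a kernel of mass at most
$$
\int_0^{\ell^2}\!\!\int|\nabla^2p_s(x)|\big(\e^{2|x|/\ell}-1\big)\,\d x\,\d s\le C\int_0^{\ell^2}\frac{\d s}{\ell\sqrt s}\le C .
$$
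Apply Lemma \ref{Le:Cl}(ii), path by path, to $\varpi\sum_k\alpha_k\widetilde G_k$ and to each $\varpi\widetilde G_k$, and add the $p$-th powers. We get $\|\varpi\cK\widetilde G\|_{L^p}\le C\|\varpi\widetilde G\|_{L^p}$. Conditional Jensen's inequality gives \eqref{k1}.

\smallskip
(2) Define $\cQ_s\Phi(t)=Q_s\Phi(t-s)$ for $t\ge s$, and $\cQ_s\Phi(t)=0$ for $t<s$. Define $\widehat\cQ_s$ from $\widehat Q_s$ in the same way. The $\cQ_s$ form a semigroup and vanish for $s>T$, so only $s\le\ell^2$ matters below. For such $s$ we have $K_s\varpi^p\le C\varpi^p$. The Markov property therefore gives
$$
\big\|(\cQ_s|\Phi|^p)^{1/p}\big\|_{(0)}^p=\E\int_s^T\!\!\int|\Phi(T-s',x,\bY_{s'})|^p\,(K_s\varpi^p)(x)\,\d x\,\d s'\le C\|\Phi\|_{(0)}^p .
$$
As $p\ge4$, this and \eqref{coup} yield an inequality of Doeblin--Fortet type:
\begin{equation}\label{DF}
\|\cQ_s\Phi\|_{(1)}\le\|\widehat\cQ_s\Phi\|_{(1)}\le C\|\Phi\|_{(0)}+C\e^{-s/240}\|\Phi\|_{(1)} .
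\end{equation}
Moving one particle by at most $r\le1$ changes $V$ by at most $1$. Hence $(\osc_r\Phi)^*\le3\Phi^*$, and \eqref{grad} gives $(\osc_rQ_s\Phi)^*\le Crs^{-1/2}(\widehat Q_s\Phi)^*$ for $s\le1$. Using \eqref{DF}, and $\cQ_s=\cQ_1\cQ_{s-1}$ for $s>1$, we find
\begin{equation}\label{smooth}
\|\osc_r\cQ_s\Phi\|_{(1)}\le C\min\big\{1,r(s\wedge1)^{-1/2}\big\}\|\Phi\|_{(1)} .
\end{equation}

Translations commute with the operation $*$, so $\|\tau_h\Phi\|_{(j)}\le\e^{2|h|/\ell}\|\Phi\|_{(j)}$ for $j=0,1$. Thus $K_s$ has norm at most $C$ for both of these norms when $s\le\ell^2$. It also follows that $\|\tau_hG-G\|_{(1)}\le2|h|^{1/2}\e^{2|h|/\ell}\|G\|_{(2)}$ for all $h$. Since $\nabla^2p_{s/2}$ has integral zero,
\begin{equation}\label{KG}
\|\nabla_0^2K_sG\|_{(1)}\le\int|\nabla^2p_{s/2}(h)|\,\|\tau_hG-G\|_{(1)}\,\d h\le Cs^{-3/4}\|G\|_{(2)} .
\end{equation}

Let $m\ge1$. By \eqref{Duh},
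$$
H=\cQ_1\cQ_{m-1}K_mH+\int_0^m\cQ_s\nabla_0^2K_sG\,\d s .
$$
The first term vanishes if $m>T$. Otherwise, by \eqref{smooth} and \eqref{DF}, its norm $\|\cdot\|_{(3)}$ is at most
$$
C\|\cQ_{m-1}K_mH\|_{(1)}\le C\|H\|_{(0)}+C\e^{-m/240}\|H\|_{(1)},
$$
with $C$ independent of $m$. For the second term we use \eqref{DF}--\eqref{KG} and, for each fixed $r\le1$,
$$
\int_0^m\min\big\{1,r(s\wedge1)^{-1/2}\big\}s^{-3/4}\,\d s\le C_mr^{1/2}.
$$
Its norm $\|\cdot\|_{(3)}$ is therefore at most $C_m\|G\|_{(2)}$. Choosing $m=m(d)$ with $C\e^{-m/240}\le\frac12$ proves \eqref{k2}.

\smallskip
(3) By \eqref{F} and \eqref{alpha}, $|f|+|\nabla_0f|\le C\omega(x)$. Since $\ell\ge4$, we have $\omega^*\le C\omega$. Moreover $\omega(x)\varpi(x)\le\omega(y)\e^{-|x-y|/\ell}$. Hence $\|f\|_{(2)}\le C\ell^{(d+2)/p}\omega(y)$.

The transposition $\iota_j$ moves two particles of $\bz'$ by $|z'_0-z'_j|$ each. So, for any $\Phi$,
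\begin{equation}\label{swap}
\e^{-V(\bz'-\bz)/4}|\Phi(\iota_j\bz')|\le\e^{|z'_0-z'_j|/2}\,\Phi^*(\bz).
\end{equation}
Put $J=G-f$. By \eqref{cj}, \eqref{alpha} and \eqref{swap}, $J^*\le C\delta H^*$. Next, moving particle $0$ of $\bz'$ moves only particle $j$ of $\iota_j\bz'$. Thus for $|h|\le1$,
$$
|\tau_hJ-J|(\bz')\le6\sum_j\Big(|\tau_hc_j-c_j|(\bz')\,|H(\iota_j\bz')|+|\tau_hc_j|(\bz')\,\osc_{|h|}H(\iota_j\bz')\Big).
$$
By \eqref{cj} and \eqref{swap} again, $(\tau_hJ-J)^*\le C\delta\big(|h|H^*+(\osc_{|h|}H)^*\big)$. Therefore $\|J\|_{(2)}\le C\delta\|H\|_{(3)}$, which proves \eqref{k3}.
\end{proof}

\section{Effective coefficients}\label{Sec:Eff}

For $\theta>0$ let $\Gamma_\theta=\theta^{-1/d}\mathbb Z^d$ be the lattice of density $\theta$, also regarded as a counting measure. Let $\Gamma^n_\theta=\Gamma_\theta\cap B_n$, with each particle labelled by its position. For $g\in\cA_0$ write
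$$
u_k^T(\bx)=\frac1T\,U_k^g(T,\bx).
$$

\begin{theorem}[Effective coefficients]\label{Thm:Eff}
Assume \eqref{A}. For $g\in\cA_0$ and $\theta>0$ the limits
$$
\bar g_T(\theta)=\lim_{n\to\infty}u^T_0(\Gamma^n_\theta),\qquad \bar g(\theta)=\lim_{T\to\infty}\bar g_T(\theta)
$$
exist. For $T\ge16$ and $\theta,\theta'>0$,
\begin{equation}\label{eff}
|\bar g_T(\theta)-\bar g(\theta)|\le C_\theta\|g\|_\cA T^{-1/24},\qquad
\theta'|\bar g(\theta')-\bar g(\theta)|\le C\|g\|_\cA|\theta'-\theta| .
\end{equation}
\end{theorem}

We let $\bar g(0)$ be the value of $g$ for a single particle. The map $g\mapsto\bar g$ is linear, preserves constants, and satisfies $|\bar g|\le\|g\|_\cA$. By \eqref{eff}, the function $\theta\mapsto\theta\bar g(\theta)$ is $C\|g\|_\cA$-Lipschitz on $[0,\infty)$. \emph{The coefficients $\bar a$ and $\bar b$ in \eqref{MV} are those obtained from $g=a$ and $g=b$.}

The proof uses three lemmas. Working componentwise, we may assume that $g$ is real and $\|g\|_\cA\le1$.

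\begin{lemma}[Locality]\label{Le:Loc}
Let $F\in\cA$ be real, $\ell\ge4$, $t\le\ell^2$ and $i\ne k$. Then
$$
|D_iU^F_k(t,\bx)|\le C\|F\|_\cA\,\ell^2\e^{-|x_i-x_k|/(4\ell)} .
$$
\end{lemma}

\begin{proof}
Let $\|F\|_\cA=1$ and $F^z=\omega_{z,\ell}(x)F(x,\eta)$, so that $F=C\ell^{-d}\int F^z\,\d z$. By Lemma \ref{Le:A}(iii) and Theorem \ref{Thm:Sens}, $|D_iU_k^{F^z}|\le C\ell^2\omega_{z,\ell}(x_i)$. By \eqref{weight}, the same quantity is at most $C\ell^2\omega_{z,\ell}(x_k)$. The smaller of the two weights is at most $\e^{-|x_i-x_k|/(4\ell)}\e^{-|z-x_k|/(2\ell)}$. Integrate in $z$.
\end{proof}

It follows that $U_k^F(t,\cdot)$ has a limit along finite sets increasing to $\Gamma_\theta$, and that this limit does not depend on the sets. In particular $\bar g_T(\theta)$ exists, and by translation invariance
\begin{equation}\label{latt}
\lim_{n\to\infty}u_k^T(\Gamma^n_\theta)=\bar g_T(\theta)\qquad\text{for every }k\in\Gamma_\theta .
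\end{equation}

The next lemma compares an arbitrary configuration with the lattice. The letter $\Lambda$ runs over the half-open cubes of a grid of side $\lambda\ge1$, and $\omega_\Lambda$ is the mean of $\omega$ on $\Lambda$. Note that
\begin{equation}\label{count}
|\Gamma_\theta(\Lambda)-\theta\lambda^d|\le C_\theta\lambda^{d-1}.
\end{equation}

\begin{lemma}[Local equilibrium]\label{Le:LE}
Let $\theta>0$, $\ell\ge4$, $T=\ell^2$, $1\le\lambda\le\ell\le R$ and $\omega=\omega_{z,R}$. For every finite configuration $\bx$, with $\eta=\sum_k\delta_{x_k}$,
$$
\sum_k\omega(x_k)\big|u_k^T(\bx)-\bar g_T(\theta)\big|\le C\sum_\Lambda\omega_\Lambda\big|\eta(\Lambda)-\theta\lambda^d\big|+C\theta R^d\Big(\frac\lambda\ell+\frac\ell R\Big)+C_\theta\frac{R^d}\lambda .
$$
\end{lemma}

\begin{proof}
Let $F=\omega(x)(g-\bar g_T(\theta))$ and $\mathcal E(\bx)=T^{-1}\sum_k|U^F_k(T,\bx)|$. By \eqref{weight}, $\mathcal E(\bx)$ differs from the left side by at most $C(\ell/R)\eta(\omega)$. Applying this to $\Gamma^n_\theta$, and using \eqref{latt} and dominated convergence, we get
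$$
\limsup_{n\to\infty}\mathcal E(\Gamma^n_\theta)\le C(\ell/R)\Gamma_\theta(\omega).
$$
By Theorem \ref{Thm:Sens}, inserting or deleting a particle in $\Lambda$ changes $\mathcal E$ by at most $C\omega_\Lambda$. Moving a particle within $\Lambda$ changes it by at most $C\omega_\Lambda\lambda/\ell$. Transform $\bx$ into $\Gamma^n_\theta$ by matching as many particles as possible in each cube, and inserting or deleting the rest. Letting $n\to\infty$, we see that the left side is at most
$$
C\sum_\Lambda\omega_\Lambda|\eta(\Lambda)-\Gamma_\theta(\Lambda)|+C\frac\lambda\ell\,\Gamma_\theta(\omega)+C\frac\ell R\big(\eta(\omega)+\Gamma_\theta(\omega)\big).
$$
To conclude, use \eqref{count}, the identity $\sum_\Lambda\omega_\Lambda\lambda^d=CR^d$, and $\eta(\Lambda)\le\theta\lambda^d+|\eta(\Lambda)-\theta\lambda^d|$.
\end{proof}

Let $\bY^n$ solve \eqref{micro} starting from $\Gamma_\theta^n$, and put $\eta^n_t=\sum_k\delta_{Y^{k,n}_t}$. The last lemma says that this configuration stays homogeneous.

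\begin{lemma}\label{Le:Hom}
Let $\ell\ge4$, $S\le\ell^2$ and $\lambda=\ell^{11/12}$. For every cube $\Lambda$ of side $\lambda$,
$$
\sup_n\E\,\eta_S^n(\Lambda)\le C_\theta\ell^d,\qquad\limsup_{n\to\infty}\E\big|\eta^n_S(\Lambda)-\theta\lambda^d\big|\le C_\theta\lambda^d\ell^{-1/12}.
$$
\end{lemma}

\begin{proof}
Let $z$ be the centre of $\Lambda$ and $\omega=\omega_{z,\ell}$. By \eqref{weight}, $\E\,\eta^n_t(\omega)\le C_\theta\ell^d$ for $t\le\ell^2$, which gives the first bound.

Put $\lambda'=\ell^{10/12}$, and let $\Lambda^\pm$ be the cubes of centre $z$ and sides $\lambda\pm\lambda'$. Choose smooth functions with $\mathbf 1_{\Lambda^-}\le\psi^-\le\mathbf 1_\Lambda\le\psi^+\le\mathbf 1_{\Lambda^+}$ and $|\nabla^j\psi^\pm|\le C\lambda'^{-j}$ for $j\le3$. It suffices to prove the second bound with $\eta^n_S(\psi)$, $\psi=\psi^\pm$, in place of $\eta_S^n(\Lambda)$.

{\it The mean.} For $\varphi\in C_c^\infty$, It\^o's formula gives $\E\varphi(Y^{k,n}_S-k)=\varphi(0)+U_k^F(S,\Gamma^n_\theta)$, where $F=a:\nabla^2\varphi(x-k)\in\cA$. By Lemma \ref{Le:Loc} and translation invariance, this has a limit which does not depend on $k$. The displacements $Y^{k,n}_S-k$ are tight, so for every $k$ they converge in law to the same random vector $\xi$. By \eqref{weight} and dominated convergence,
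$$
\lim_{n\to\infty}\E\,\eta^n_S(\psi)=\E\sum_{k\in\Gamma_\theta}\psi(k+\xi).
$$
Counting lattice points in translates of $\Lambda^\pm$, we see that this differs from $\theta\lambda^d$ by at most $C_\theta\lambda^{d-1}\lambda'=C_\theta\lambda^d\ell^{-1/12}$.

{\it The variance.} Now let $F=a:\nabla^2\psi(x)$ and $\Xi(t,\bx)=\sum_k(\psi(x_k)+U^F_k(t,\bx))$. Then $\Xi(S-t,\bY^n_t)$ is a martingale with terminal value $\eta^n_S(\psi)$. Since $|\nabla^2\psi|+|\nabla^3\psi|\le C\lambda'^{-2}\omega$, Theorem \ref{Thm:Sens} gives $|\nabla_i\Xi|\le C\ell\lambda'^{-2}\omega(x_i)$. By It\^o's isometry,
$$
\operatorname{Var}\eta^n_S(\psi)\le C\ell^2\lambda'^{-4}\int_0^S\E\,\eta^n_t(\omega)\,\d t\le C_\theta\ell^{d+2/3}\le C_\theta\lambda^{2d}\ell^{-1/6}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Eff}]
Put $m(t)=t\bar g_t(\theta)$, and let $0<S\le T=\ell^2$ with $\ell\ge4$. By the Markov property and \eqref{latt}, for each $k\in\Gamma_\theta$,
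$$
\gamma:=\frac{m(S+T)-m(S)-m(T)}T=\lim_{n\to\infty}\E\big[u_k^T(\bY^n_S)-\bar g_T(\theta)\big].
$$
Multiply by $\omega(k)$, where $\omega=\omega_{0,R}$, and sum over $k$. By \eqref{weight},
$$
\Gamma_\theta(\omega)|\gamma|\le\limsup_{n\to\infty}\E\sum_k\omega(Y^{k,n}_S)\big|u_k^T(\bY^n_S)-\bar g_T(\theta)\big|+C\frac\ell R\,\Gamma_\theta(\omega).
$$
Apply Lemmas \ref{Le:LE} and \ref{Le:Hom} with $\lambda=\ell^{11/12}$, divide by $R^d$, and let $R\to\infty$. We obtain $|\gamma|\le C_\theta\ell^{-1/12}$, that is,
$$
|m(S+T)-m(S)-m(T)|\le C_\theta T^{23/24}.
$$
Taking $S=T$ shows that $M(t)=\lim_j2^{-j}m(2^jt)$ exists for all $t>0$, and that $|M(T)-m(T)|\le C_\theta T^{23/24}$ for $T\ge16$. The same inequality for general $S$ shows that $M$ is additive. Since $|M(t)|\le t$, it is linear. This proves the existence of $\bar g(\theta)$ and the first bound in \eqref{eff}.

For the second, apply Lemma \ref{Le:LE} to $\bx=\Gamma^n_{\theta'}$. Let $n\to\infty$, divide by $R^d$, and let $R\to\infty$. By \eqref{latt} and \eqref{count},
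$$
\theta'|\bar g_T(\theta')-\bar g_T(\theta)|\le C|\theta'-\theta|+C_{\theta,\theta'}(\lambda/\ell+1/\lambda).
$$
Take $\lambda=\sqrt\ell$ and let $\ell\to\infty$.
\end{proof}

\begin{remark}
Let $\sigma=\I+\kappa g$ with $g\in\cA_0$ fixed, and let $\Pi_\theta$ be a Poisson process of intensity $\theta$. Then, as $\kappa\to0$,
$$
\bar a(\theta)=\tfrac12\I+\tfrac\kappa2\,\E\big[(g+g^\top)(0,\Pi_\theta)\big]+o(\kappa),
$$
where $g$ is extended to $\Pi_\theta$ using the decay in \eqref{norm}. Indeed, both limits in Theorem \ref{Thm:Eff} are uniform in small $\kappa$, and finite systems depend continuously on $\kappa$. For $\kappa=0$ the particles are independent Brownian motions, and the configuration seen from one of them converges to $\Pi_\theta$ by the Poisson limit theorem. Thus $\bar a$ is in general not constant, and it differs from the mean-field expression, in which $\Pi_\theta$ is replaced by its mean.
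\end{remark}

\section{Propagation of chaos}\label{Sec:PoC}

We return to \eqref{PS}, with $\eps=N^{-1/d}$. Spaces of continuous paths on $[0,\infty)$ carry the topology of locally uniform convergence.

\begin{theorem}[Hydrodynamic limit and propagation of chaos]\label{Thm:PoC}
Assume \eqref{A}, and let $\pi$ be any probability measure on $\R^d$.
\begin{enumerate}
\item Equation \eqref{MV} has a weak solution $X$, and its law is unique.
\item Suppose that $\frac1N\sum_k\delta_{X^k_0}\to\pi$ weakly, in probability. For $g\in\cA_0$ put $\mathsf G^k_t=\int_0^tg_k(\bX_s/\eps)\,\d s$. Then
$$
\bm^N:=\frac1N\sum_{k=1}^N\delta_{(X^k,\mathsf G^k)}\ \longrightarrow\ {\rm law}\Big(X,\int_0^\cdot\bar g(\rho_s(X_s))\,\d s\Big)
$$
weakly, in probability.
\end{enumerate}
\end{theorem}

We begin with uniqueness. The Fokker--Planck equation of \eqref{MV} is
\begin{equation}\label{FP}
\partial_t\rho=\nabla^2:\big(\rho\,\bar a(\rho)\big)-\nabla\cdot\big(\rho\,\bar b(\rho)\big),\qquad\rho_0=\pi .
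\end{equation}
Put $q=(d+1)/d$. By a solution of \eqref{FP} we mean a family of probability densities, lying in $L^q([0,t]\times\R^d)$ for all $t$, that satisfies the equation against all $C_b^{1,2}$ functions vanishing for large times.

\begin{lemma}\label{Le:Uni}
Equation \eqref{FP} has at most one solution, and weak solutions of \eqref{MV} are unique in law.
\end{lemma}

\begin{proof}
By Theorem \ref{Thm:Eff}, $\Psi(\theta)=\theta(\bar a(\theta)-\frac12\I)$ is $C\delta$-Lipschitz and $\Psi_b(\theta)=\theta\bar b(\theta)$ is $C_b$-Lipschitz. Let $\rho,\rho'$ be solutions which agree a.e.\ on $[0,t_0]$, where $t_0\ge0$, and put $\mathcal S=(t_0,t_0+\tau)\times\R^d$. For $f\in C_c^\infty(\mathcal S)$, test the equations with $\varphi(t)=\int_t^\infty p_{s-t}*f(s)\,\d s$. By Lemma \ref{Le:Cl}(ii),
\begin{align*}
\int_{\mathcal S}(\rho-\rho')f&=\int_{\mathcal S}(\Psi(\rho)-\Psi(\rho')):\nabla^2\varphi+(\Psi_b(\rho)-\Psi_b(\rho'))\cdot\nabla\varphi\\
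&\le(C\delta+C_b\sqrt\tau)\,\|\rho-\rho'\|_{L^q(\mathcal S)}\|f\|_{L^{d+1}(\mathcal S)} .
\end{align*}
If $\delta_0$ and $\tau$ are small, then $\rho=\rho'$ on $\mathcal S$. Iterating gives the first assertion.

By Lemma \ref{Le:Cl}(iii) and It\^o's formula, the density of any weak solution of \eqref{MV} solves \eqref{FP}. Hence all weak solutions solve the same linear martingale problem. Since $|\bar a-\frac12\I|\le2\delta$, Lemma \ref{Le:Cl}(iv) applies.
\end{proof}

In the next two lemmas, $g\in\cA_0$ is real with $\|g\|_\cA\le1$. For a macroscopic length $r\in(0,1]$ and $N$ large, put
$$
\ell=r/\eps\ge4,\qquad v_k^{N,r}(\bx)=u_k^{\ell^2}(\bx/\eps).
$$
Recall that $u_k$ is defined by the dynamics without drift.

\begin{lemma}\label{Le:Time}
For $t>0$ let $\Theta_{N,r}=\frac1N\sum_k\big|\mathsf G^k_t-\int_0^tv_k^{N,r}(\bX_s)\,\d s\big|$. Then $\E\,\Theta_{N,r}\le C_{t,b}\,r$.
\end{lemma}

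\begin{proof}
Put $\zeta^k_s=r^{-2}(\mathsf G^k_{s+r^2}-\mathsf G^k_s)$ and $\hat\zeta^k_s=\E[\zeta^k_s|\cF_s]$. Then $|\mathsf G^k_t-\int_0^t\zeta^k_s\,\d s|\le r^2$. The variables $\zeta^k_s-\hat\zeta^k_s$ are bounded by $2$ and are orthogonal at times more than $r^2$ apart. Hence
$$
\E\Big|\int_0^t(\zeta^k_s-\hat\zeta^k_s)\,\d s\Big|^2\le8tr^2 .
$$
For fixed $s$, the process $\widetilde\bY_\tau=\eps^{-1}\bX_{s+\eps^2\tau}$ solves \eqref{micro} with the additional drift $\eps b_i$. It\^o's formula for $U_k^g(\ell^2-\tau,\widetilde\bY_\tau)$ gives
$$
\hat\zeta^k_s-v^{N,r}_k(\bX_s)=\frac\eps{\ell^2}\,\E\Big[\int_0^{\ell^2}\sum_i(b_i\cdot\nabla_iU^g_k)(\ell^2-\tau,\widetilde\bY_\tau)\,\d\tau\,\Big|\,\cF_s\Big].
$$
Theorem \ref{Thm:Sens} with $\omega\equiv1$ gives $\sum_k|\nabla_iU^g_k|\le C\ell$. Thus $\frac1N\sum_k|\hat\zeta^k_s-v_k^{N,r}(\bX_s)|\le C_b\,\eps\ell=C_b\,r$.
\end{proof}

Let $\kappa_R$ be the probability density proportional to $\omega_{0,R}$. For a probability density $\rho$ put
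$$
o_R(\rho)=\iint\kappa_R(x-z)|\rho(x)-\rho(z)|\,\d x\,\d z .
$$
This is at most $2$ and tends to $0$ as $R\to0$.

\begin{lemma}\label{Le:Space}
Let $\bx^N\in(\R^d)^N$ be such that $\mu^N=\frac1N\sum_k\delta_{x_k^N}$ converges weakly to a probability density $\rho$. For $R\ge r$ put $\beta_R=\kappa_R*(\bar g\circ\rho)$. Then
$$
\limsup_{N\to\infty}\frac1N\sum_k\big|v_k^{N,r}(\bx^N)-\beta_R(x^N_k)\big|\le C\,o_R(\rho)+Cr/R .
$$
\end{lemma}

\begin{proof}
The average on the left is at most $\int I_N(z)\,\d z$, where
$$
I_N(z)=\frac1N\sum_k\kappa_R(x_k^N-z)\big|v_k^{N,r}(\bx^N)-\bar g(\rho(z))\big| .
$$
Fix $z$ with $\theta=\rho(z)>0$, and fix $\lambda\le r$. Apply Lemma \ref{Le:LE} to $\bx^N/\eps$, with centre $z/\eps$ and lengths $\lambda/\eps,\ r/\eps,\ R/\eps$. Since $\eps^d=1/N$ and $\bar g_{\ell^2}(\theta)\to\bar g(\theta)$, we get, as $N\to\infty$,
$$
I_N(z)\le CR^{-d}\sum_\Lambda(\omega_{z,R})_\Lambda\big|\mu^N(\Lambda)-\theta\lambda^d\big|+C\theta\Big(\frac\lambda r+\frac rR\Big)+o(1).
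$$
Here the cubes have the fixed side $\lambda$, so $\sum_\Lambda|\mu^N(\Lambda)-\int_\Lambda\rho|\to0$. Letting $N\to\infty$ and then $\lambda\to0$ gives
$$
\limsup_{N\to\infty}I_N(z)\le C\int\kappa_R(x-z)|\rho(x)-\rho(z)|\,\d x+C\rho(z)\frac rR .
$$
This also holds when $\rho(z)=0$, because $I_N\le2\kappa_R*\mu^N$. The latter functions converge pointwise and in $L^1$, so Fatou's lemma allows us to integrate the inequality in $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:PoC}]
We enlarge $g$ so that $a$ and $b$ are among its components. Let $(X,\mathsf G)$ be the canonical process, and let $\mathsf A,\mathsf B$ be the components of $\mathsf G$ corresponding to $a,b$.

{\bf Step 1.} The coefficients are bounded, so the mean measures $\E\bm^N$ are tight. Hence so are the laws of $\bm^N$ (see \cite[Ch.~I.2]{Szn91}). Along a subsequence, by Skorokhod's representation, we may assume that $\bm^N\to\bm$ almost surely. Under $\bm$, the variable $X_0$ has law $\pi$, the path $\mathsf G$ is Lipschitz, $|\dot{\mathsf A}-\frac12\I|\le2\delta$ and $|\dot{\mathsf B}|\le\|b\|_\cA$.

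For $\xi\in\R^d$ put $\mathsf E_t=\exp(\mathrm i\,\xi\cdot(X_t-\mathsf B_t)+\xi\cdot\mathsf A_t\xi)$. Evaluated on the $N$ particles, these are orthogonal martingales, bounded on bounded time intervals. So if $s<t$ and $h$ is a bounded continuous function of the path up to time $s$, then
$$
\E\big|\bm^N\big(h(\mathsf E_t-\mathsf E_s)\big)\big|^2=O(1/N).
$$
Using countably many $\xi,s,t,h$, we conclude that, almost surely, $X-X_0-\mathsf B$ is an $\bm$-martingale with bracket $2\mathsf A$. By Lemma \ref{Le:Cl}(iii), the law of $X_s$ under $\bm$ has a density $\rho_s$ for a.e.\ $s$. At this stage $\rho$ may be random.

{\bf Step 2.} Fix $t>0$ and a real component of $g$, normalized as above. The variable $\Theta_{N,r}$ is a measurable function of $\bm^N$. By Lemma \ref{Le:Time} and Fatou's lemma, $\E\sum_j\liminf_N\Theta_{N,2^{-j}}<\infty$. Fix a sample point at which this series converges and the conclusions of Step 1 hold.

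Let $\beta_R(s,\cdot)=\kappa_R*(\bar g\circ\rho_s)$. This function is bounded and Lipschitz in space, uniformly in $s$. So $|\mathsf G_t-\int_0^t\beta_R(s,X_s)\,\d s|$ is a continuous functional, bounded on the supports of $\bm^N$ and $\bm$. For a.e.\ $s$, Lemma \ref{Le:Space} applies to the configurations at time $s$. With $r=2^{-j}\le R$ we obtain
$$
\int\Big|\mathsf G_t-\int_0^t\beta_R(s,X_s)\,\d s\Big|\,\d\bm\le\liminf_{N\to\infty}\Theta_{N,r}+C\int_0^to_R(\rho_s)\,\d s+Ct\frac rR .
$$
Let $j\to\infty$ and then $R\to0$. The right side tends to $0$. Also $\beta_R\to\bar g\circ\rho$ almost everywhere, and hence in $L^1(\rho_s(x)\,\d x\,\d s)$ on $[0,t]$. Doing this for all rational $t$ and all components, we find that almost surely
$$
\mathsf G=\int_0^\cdot\bar g(\rho_s(X_s))\,\d s\qquad\bm\text{-a.s.}
$$

{\bf Step 3.} In particular $\dot{\mathsf A}_s=\bar a(\rho_s(X_s))$ and $\dot{\mathsf B}_s=\bar b(\rho_s(X_s))$. By Step 1 and L\'evy's theorem, $X$ under $\bm$ is a weak solution of \eqref{MV}, with $W=\int(2\dot{\mathsf A})^{-1/2}\,\d(X-\mathsf B)$. Since independent initial positions of law $\pi$ satisfy the hypothesis of (2), this and Lemma \ref{Le:Uni} prove (1). It follows that $\bm$ is the deterministic measure in the statement, whatever the subsequence. This proves (2).
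\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:model}]
By Lemma \ref{Le:A}(i), assumption \eqref{A} holds if $\delta_1$ is small. The regularity of $\bar a,\bar b$ is given by \eqref{eff}, and Theorem \ref{Thm:PoC} applies. For exchangeable particles, convergence of the empirical measure to a deterministic limit is equivalent to assertion (2), by \cite[Proposition I.2.2]{Szn91}.
\end{proof}

Taking time marginals in Theorem \ref{Thm:PoC} gives the hydrodynamic limit in its usual form.

\begin{corollary}
Assume \eqref{A}. For every probability measure $\pi$, equation \eqref{FP} has exactly one solution, and $\rho_t\,\d x$ has a weakly continuous version $\mu_t$. If $\frac1N\sum_k\delta_{X^k_0}\to\pi$ in probability, then $\frac1N\sum_k\delta_{X^k_t}\to\mu_t$ in probability for every $t\ge0$.
\end{corollary}

\appendix
\section{Proofs of Lemma \ref{Le:A} and Lemma \ref{Le:Coup}}

\begin{proof}[Proof of Lemma \ref{Le:A}]
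(i) We have $|\nabla\chi|\le2\chi$, and deleting a particle $j\ne i$ decreases $n_i$ by a factor of at most $2$. For either observable it follows that
$$
|g_i|+|\nabla_ig_i|\le C,\qquad |D_jg_i|+|\nabla_jg_i|\le C\chi(x_i-x_j)/n_i\quad(j\ne i).
$$
Thus $\sum_j|\nabla_jg_i|\le C$. If $x_i$ lies in a unit cube $\Lambda$ containing $m$ particles, then $n_i\ge m/C$. Hence $\sum_{i:\,x_i\in\Lambda}1/n_i\le C$, and
$$
\sum_i\e^{|x_i-x_j|}\frac{\chi(x_i-x_j)}{n_i}\le C\sum_\Lambda\e^{-{\rm dist}(x_j,\Lambda)}\le C .
$$

(ii) Let $\|g\|_\cA=1$ and $J=\{j:|x_j-y_j|>1\}$. First move the particles of $J$, one at a time. Each move is a deletion followed by an insertion, so it changes the vector $(g_i)_i$ by at most $2$ in $\ell^1$. The total change is at most $2|J|$ in $\ell^1$ and $2$ in $\ell^\infty$, hence at most $2|J|^{1/2}$ in $\ell^2$. Then move the other particles simultaneously along segments. The matrix $(|\nabla_jg_i|)$ has row and column sums at most $1$. By Schur's test, the change in $\ell^2$ is at most $(\sum_{j\notin J}|x_j-y_j|^2)^{1/2}$. Add the two bounds.

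(iii) Use $|\phi(x_k)|\le\omega(x_i)\e^{|x_i-x_k|}$ and the product rule.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Le:Coup}]
The semigroup $Q_s$ is that of $\d\bZ=\varsigma(\bZ)\,\d\bW$, where $\varsigma$ is block diagonal with blocks $\I/\sqrt2,\sigma_1,\dots,\sigma_N$. We have $\|\varsigma^{-1}\|_{\rm op}\le2$. Put $\Delta\varsigma=\varsigma(\bz')-\varsigma(\bz)$. Since $|\nabla_jV(\bz)|^2\ge\frac12(|z_j|^2\wedge1)$, Lemma \ref{Le:A}(ii) gives
\begin{equation}\label{Dsig}
\|\Delta\varsigma\|_{\rm op}\le2\delta,\qquad|\Delta\varsigma|\le3\delta|\bz'-\bz|,\qquad|\Delta\varsigma|^2\le18\delta^2|\nabla V(\bz'-\bz)|^2 .
\end{equation}

{\it Proof of \eqref{coup}.} Let $\widetilde V=\varphi(V)$, where $\varphi(v)=\sqrt{v^2+2v}$. Then $V\le\widetilde V\le V+1$, and $\widetilde V$ is smooth away from $0$. As $\varphi$ is concave and $\varphi'\ge1$,
$$
\nabla^2\widetilde V\le\varphi'(V)\,\I,\qquad\varphi'(V)|\nabla V|^2\le|\nabla\widetilde V|^2 .
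$$
The function $\varkappa(v)=1-(1+v)^{-2}$ is increasing and subadditive, and $\varphi'^2=1/\varkappa$. Therefore
$$
|\nabla\widetilde V(\bz)|^2=\frac{\sum_j\varkappa(\langle z_j\rangle-1)}{\varkappa(V(\bz))}\in[1,N+1]\qquad(\bz\ne0).
$$

Let $\bZ$ start from $\bz$, and put $\gamma=1/24$. Let $\bZ'$ start from $\bz'$ and solve
$$
\d\bZ'=\varsigma(\bZ')(\d\bW-\beta\,\d t),\qquad\beta=\gamma\,\varsigma(\bZ')^{-1}\nabla\widetilde V(\bZ'-\bZ),
$$
up to the first time $\tau$ at which $\bZ'=\bZ$. This is well defined, because the coefficients are bounded, and locally Lipschitz off the diagonal. After $\tau$, put $\beta=0$ and $\bZ'=\bZ$. Let $M_s=\exp(\int_0^s\beta\cdot\d\bW-\frac12\int_0^s|\beta|^2\d t)$. Since $\beta$ is bounded, Girsanov's theorem gives $Q_s|\Phi|^2(\bz')=\E[M_s|\Phi(\bZ'_s)|^2]$.

By It\^o's formula and \eqref{Dsig}, before $\tau$ the drift of $M^2\e^{\widetilde V(\bZ'-\bZ)}$, divided by this process, is at most
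\begin{align*}
&-|\beta|^2-\gamma|\nabla\widetilde V|^2+9\delta^2|\nabla\widetilde V|^2+\tfrac12\big|2\beta+(\Delta\varsigma)^\top\nabla\widetilde V\big|^2\\
&\qquad\le(-\gamma+12\gamma^2+13\delta^2)|\nabla\widetilde V|^2\le-\tfrac1{60}.
\end{align*}
Here we used $|\beta|\le2\gamma|\nabla\widetilde V|$ and $\delta\le1/60$. Localization and Fatou's lemma now give
$$
\E\Big[M_s^2\exp\Big(V(\bZ_s'-\bZ_s)+\frac{s\wedge\tau}{60}\Big)\Big]\le\e^{1+V(\bz'-\bz)} .
$$
On $\{\tau\le s\}$ we have $\Phi(\bZ'_s)=\Phi(\bZ_s)$. On $\{\tau>s\}$ we have $|\Phi(\bZ'_s)|^2\le\e^{V(\bZ'_s-\bZ_s)/2}\Phi^*(\bZ_s)^2$. The Cauchy--Schwarz inequality on each event yields
$$
Q_s|\Phi|^2(\bz')\le\e^{(1+V(\bz'-\bz))/2}\Big[\big(Q_s|\Phi|^4(\bz)\big)^{1/2}+\e^{-s/120}\big(Q_s(\Phi^*)^4(\bz)\big)^{1/2}\Big].
$$
Take square roots, multiply by $\e^{-V(\bz'-\bz)/4}$, and take the supremum over $\bz'$.

{\it Proof of \eqref{grad}.} Suppose first that $\varsigma$ is smooth, and let $J_t$ be the derivative of $\bZ_t$ with respect to $\bz$ in the direction $\bh$. By \eqref{Dsig}, $\E|J_t|^2\le\e^{9\delta^2t}|\bh|^2$. The Bismut--Elworthy--Li formula \cite{EL94} states that
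$$
\partial_\bh Q_s\Phi(\bz)=\frac1s\,\E\Big[\Phi(\bZ_s)\int_0^s\varsigma(\bZ_t)^{-1}J_t\cdot\d\bW_t\Big].
$$
Hence $|\partial_\bh Q_s\Phi|\le3s^{-1/2}|\bh|\,\widehat Q_s\Phi$ for $s\le1$, and \eqref{grad} follows by integration. In general, mollify $\varsigma$. This preserves the Lipschitz bound and the bound on the inverse, and both sides of \eqref{grad} pass to the limit.
\end{proof}

\begin{thebibliography}{GLMS90}
\bibitem[ATW06]{ATW06} M. Arnaudon, A. Thalmaier and F.-Y. Wang. Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below. {\em Bull. Sci. Math.}, 130:223--233, 2006.
\bibitem[BGRS06]{BGRS06} C. Bahadoran, H. Guiol, K. Ravishankar and E. Saada. Euler hydrodynamics of one-dimensional attractive particle systems. {\em Ann. Probab.}, 34:1339--1369, 2006.
\bibitem[BK13]{BK13} J. Bricmont and A. Kupiainen. Diffusion in energy conserving coupled maps. {\em Comm. Math. Phys.}, 321:311--369, 2013.
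\bibitem[BM26]{BM26} D. Belomestny and E. Morozova. Density-dependent McKean--Vlasov diffusions: subgaussian occupancy bounds and polynomial propagation of chaos. arXiv:2607.19583, 2026.
\bibitem[BR20]{BR20} V. Barbu and M. R\"ockner. From nonlinear Fokker--Planck equations to solutions of distribution dependent SDE. {\em Ann. Probab.}, 48:1902--1920, 2020.
\bibitem[CDHJ21]{CDHJ21} L. Chen, E. S. Daus, A. Holzinger and A. J\"ungel. Rigorous derivation of population cross-diffusion systems from moderately interacting particle systems. {\em J. Nonlinear Sci.}, 31:94, 2021.
\bibitem[CF21]{CF21} P.-E. Chaudru de Raynal and N. Frikha. From the backward Kolmogorov PDE on the Wasserstein space to propagation of chaos for McKean--Vlasov SDEs. {\em J. Math. Pures Appl.}, 156:1--124, 2021.
\bibitem[EL94]{EL94} K. D. Elworthy and X.-M. Li. Formulae for the derivatives of heat semigroups. {\em J. Funct. Anal.}, 125:252--286, 1994.
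\bibitem[GGM22]{GGM22} A. Giunti, C. Gu and J.-C. Mourrat. Quantitative homogenization of interacting particle systems. {\em Ann. Probab.}, 50:1885--1946, 2022.
\bibitem[GGP24]{GGP24} J. Grass, A. Guillin and C. Poquet. Sharp propagation of chaos for McKean--Vlasov equation with non constant diffusion coefficient. arXiv:2410.20874, 2024.
\bibitem[GLMS90]{GLMS90} P. L. Garrido, J. L. Lebowitz, C. Maes and H. Spohn. Long-range correlations for conservative dynamics. {\em Phys. Rev. A}, 42:1954--1968, 1990.
\bibitem[GPV88]{GPV88} M. Z. Guo, G. C. Papanicolaou and S. R. S. Varadhan. Nonlinear diffusion limit for a system with nearest neighbor interactions. {\em Comm. Math. Phys.}, 118:31--59, 1988.
\bibitem[JLS09]{JLS09} M. Jara, C. Landim and S. Sethuraman. Nonequilibrium fluctuations for a tagged particle in mean-zero one-dimensional zero-range processes. {\em Probab. Theory Related Fields}, 145:565--590, 2009.
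\bibitem[JM98]{JM98} B. Jourdain and S. M\'el\'eard. Propagation of chaos and fluctuations for a moderate model with smooth initial data. {\em Ann. Inst. H. Poincar\'e Probab. Statist.}, 34:727--766, 1998.
\bibitem[KL99]{KL99} C. Kipnis and C. Landim. {\em Scaling Limits of Interacting Particle Systems}. Springer, 1999.
\bibitem[KP17]{KP17} N. V. Krylov and E. Priola. Poisson stochastic process and basic Schauder and Sobolev estimates in the theory of parabolic equations. {\em Arch. Ration. Mech. Anal.}, 225:1089--1126, 2017.
\bibitem[Kry80]{Kry80} N. V. Krylov. {\em Controlled Diffusion Processes}. Springer, 1980.
\bibitem[LSU68]{LSU68} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva. {\em Linear and Quasi-linear Equations of Parabolic Type}. Amer. Math. Soc., 1968.
\bibitem[Mau91]{Mau91} B. Maurey. Some deviation inequalities. {\em Geom. Funct. Anal.}, 1:188--197, 1991.
\bibitem[Oel85]{Oel85} K. Oelschl\"ager. A law of large numbers for moderately interacting diffusion processes. {\em Z. Wahrsch. Verw. Gebiete}, 69:279--322, 1985.
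\bibitem[Rez94]{Rez94} F. Rezakhanlou. Propagation of chaos for symmetric simple exclusions. {\em Comm. Pure Appl. Math.}, 47:943--957, 1994.
\bibitem[Spo91]{Spo91} H. Spohn. {\em Large Scale Dynamics of Interacting Particles}. Springer, 1991.
\bibitem[SV79]{SV79} D. W. Stroock and S. R. S. Varadhan. {\em Multidimensional Diffusion Processes}. Springer, 1979.
\bibitem[Szn91]{Szn91} A.-S. Sznitman. Topics in propagation of chaos. In {\em \'Ecole d'\'Et\'e de Probabilit\'es de Saint-Flour XIX---1989}, pages 165--251. Springer, 1991.
\bibitem[TC08]{TC08} J. Tailleur and M. E. Cates. Statistical mechanics of interacting run-and-tumble bacteria. {\em Phys. Rev. Lett.}, 100:218103, 2008.
\bibitem[Var91]{Var91} S. R. S. Varadhan. Scaling limits for interacting diffusions. {\em Comm. Math. Phys.}, 135:313--353, 1991.
\bibitem[Wan11]{Wan11} F.-Y. Wang. Harnack inequality for SDE with multiplicative noise and extension to Neumann semigroup on nonconvex manifolds. {\em Ann. Probab.}, 39:1449--1467, 2011.
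\bibitem[Yau91]{Yau91} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models. {\em Lett. Math. Phys.}, 22:63--80, 1991.
\bibitem[Zha20]{Zha20} G. Zhao. Existence and uniqueness for McKean--Vlasov equations with singular interactions. arXiv:2003.04829, 2020.
\end{thebibliography}

\end{document}
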